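\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Tors}{\operatorname{Tors}}
\newtheorem{theorem}{Theorem}

\title{Symplectic $4$--manifolds with the homotopy type\\ of an $S^2$--bundle over $T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A symplectic 4--manifold homeomorphic to a surface ruled over a curve of genus
at least two is itself ruled. Whether this holds over the torus is an open
problem. We prove that it does unless the canonical class is a positive
multiple of the class of the sphere fiber, a case which we do not settle. The
relative problem is solved completely: there is no exotic symplectic
$T^2\times D^2$ which is standard near the boundary. Both results come from a
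formula for the homology of abelian covers in terms of Seiberg--Witten
invariants. The formula is classical for the product of a circle with a
3--manifold, and we prove it without assuming any symmetry.
\end{abstract}

\section{Introduction}

Ruled surfaces are among the simplest symplectic 4--manifolds with $b_+=1$, and
one would like to know whether they can be recognized from their topology. In
this paper we study this question for surfaces ruled over the torus.

We first recall why the torus is the borderline case. Let $K$ be the canonical
class of a closed minimal symplectic 4--manifold $(X,\omega)$. If $K^2<0$ or
$K\cdot[\omega]<0$, then $X$ is rational or ruled \cite{liu,oo}. When $b_+=1$
we have
$$K^2=2\chi+3\sigma=9-4b_1-b_-,$$
so a symplectic manifold homeomorphic to an $S^2$--bundle over a surface of
genus at least two is ruled. In genus zero, exotic symplectic copies of both
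$S^2$--bundles have recently been announced \cite{pencils}; see also
\cite{baykur}. In genus one the formula gives $K^2=0$. An exotic copy would
have Kodaira dimension zero or one with $b_+=1$ and $b_1=2$, a class of
manifolds discussed by McDuff and Salamon in \cite{ms}.

There are many candidates with the right cohomology ring. If $Y$ is
zero-surgery on a fibered knot of genus $g$, then $S^1\times Y$ is a symplectic
homology $T^2\times S^2$ with $K=(2g-2)[T^2]$. For $g>0$ its fundamental group
is too large, and gauge theory detects this. By Meng and Taubes \cite{mt} the
Seiberg--Witten invariant is given by the Alexander polynomial of the knot, and
by Fox \cite{fox} that polynomial computes the homology of the cyclic covers.
Friedl and Vidussi used the link between Seiberg--Witten invariants and finite
covers to decide which products $S^1\times Y$ are symplectic \cite{fv}. Such
arguments need a 3--manifold. For general 4--manifolds the closest results are
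those which determine the invariant of a spin structure modulo two
\cite{rs,bauer,li}. They restrict the topology when $K$ is torsion.

We show that every other candidate whose canonical class points along the torus
fails as well. Homology and cohomology are identified by Poincar\'e duality
throughout.

\begin{theorem}\label{thm:1}
Let $(X,\omega)$ be a closed symplectic 4--manifold which is homotopy
equivalent to an $S^2$--bundle over $T^2$. Let $S$ be the class of the fiber,
with the sign chosen so that $[\omega]\cdot S>0$. If $K$ is not a positive
multiple of $S$, then $(X,\omega)$ is ruled. In particular, $X$ is
diffeomorphic to the bundle whenever $c_1(X)$ is nonzero on $\pi_2(X)$.
\end{theorem}

We have not been able to exclude the case $K=mS$ with $m>0$, and we know of no
example of it. So Theorem \ref{thm:1} stops short of a full solution of the
closed problem. This case cannot occur in the relative problem.

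\begin{theorem}\label{thm:2}
Let $V$ be a compact symplectic 4--manifold. Suppose that there is a
homeomorphism from $V$ to $T^2\times D^2$ which is a symplectomorphism near the
boundary for a product symplectic form. Then $V$ is diffeomorphic to
$T^2\times D^2$.
\end{theorem}

By contrast, the pieces used in symplectic knot surgery \cite{fs} give
infinitely many $V$ which are standard near the boundary and have the homology
of $T^2\times D^2$.

Both theorems follow from a statement about covers. Suppose that $b_1(X)=2$.
Let $u\in H^2(X;\BZ)$ be the cup product of the two elements of a basis of
$H^1(X;\BZ)$. Identify $H_1(X;\BZ)/\Tors$ with $\BZ^2$, and call a subgroup
$\Lambda\subset\BZ^2$ of finite index a {\em lattice}. Each lattice determines
a finite abelian cover $X_\Lambda$ of $X$.

\begin{theorem}\label{thm:3}
Let $(X,\omega)$ be a closed connected symplectic 4--manifold with $\chi=0$ and
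$b_1=2$. Suppose that, in real cohomology, $u\neq0$ and $K$ is not a nonzero
multiple of $u$. Then one of the following holds:
\begin{enumerate}
\item $(X,\omega)$ is ruled,
\item $b_1(X_\Lambda)>2$ for some lattice $\Lambda$, or
\item there are a lattice $\Lambda$ and a constant $c>1$ such that
$$|\Tors H_1(X_{n\Lambda};\BZ)|>c^n$$
for infinitely many $n$.
\end{enumerate}
\end{theorem}

The three cases are realized by $S^1\times Y$ for the unknot, the trefoil, and
the figure eight knot.

The proof computes the Gromov invariants of the covers in two ways. Wall
crossing packages them into polynomials of a fixed degree whose values at $1$
are, up to sign, the orders of the torsion subgroups. Counting tori, with a
formula of Ionel and Parker \cite{ip}, shows that these polynomials are related
by Hecke operators. The rest is algebra.

\section{The wall crossing formula}\label{sec:wall}

Until \S\ref{sec:ruled} the manifold $X$ is as in Theorem \ref{thm:3}. We write
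$\equiv$ for equality modulo torsion.

Since $\chi=0$ we have $b_2=2$. The class $u$ is nonzero and has square zero,
so $b_+=b_-=1$ and $K^2=0$. The real classes of square zero form two rational
lines, neither of which is orthogonal to $[\omega]$. One of them contains $u$.
Let $v$ be a primitive integral generator of the other, and choose signs so
that $u$ and $v$ pair positively with $[\omega]$. Then
$$q=u\cdot v>0 \qquad\mbox{and}\qquad K\equiv(d-2)v$$
for some integer $d$. Note that $X$ contains no sphere of square $-1$: a sphere
is orthogonal to $u$, and every class orthogonal to $u$ has square zero.

Let $\Gr:H^2(X;\BZ)\to\BZ$ be the Gromov invariant of Taubes \cite{t1}. It
satisfies $\Gr(0)=1$, and $\Gr(e)=0$ for all other $e$ with
$e\cdot[\omega]\leq0$. As there are no spheres of square $-1$, the number
$\Gr(e)$ equals the Seiberg--Witten invariant, in the chamber determined by
$\omega$, of the canonical $\mathrm{Spin}^c$ structure twisted by $e$
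\cite{t2}. By charge conjugation, whose sign is $(-1)^{(\chi+\sigma)/4}=1$, the
invariant of the same structure in the other chamber is $\Gr(K-e)$. The wall
crossing formula \cite{ll,ot} therefore takes the following form.

\begin{theorem}[Taubes, Li--Liu]\label{thm:wall}
There is a sign $\varepsilon=\pm1$, independent of $e$, such that
$$\Gr(e)-\Gr(K-e)=\frac{\varepsilon}{2}\,(2e-K)\cdot u$$
for every $e\in H^2(X;\BZ)$ with $e^2=K\cdot e$.
\end{theorem}

We apply this along the line spanned by $v$. Set
$$g_k=\sum_{e\equiv kv}\Gr(e),\qquad G_X(t)=\sum_{k\geq0}g_kt^k,\qquad
P_X(t)=(1-t)^2\,G_X(t).$$
Then $g_0=1$ and $g_k=0$ for $k<0$. The sum defining $g_k$ has
$\tau=|\Tors H_1(X;\BZ)|$ terms, so Theorem \ref{thm:wall} gives
\begin{equation}\label{eq:wall}
g_k-g_{d-2-k}=\varepsilon\tau q\left(k-\frac{d-2}{2}\right)
\end{equation}
for all $k\in\BZ$. The second difference of the right side vanishes. Hence the
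coefficients of $t^k$ and $t^{d-k}$ in $P_X$ are equal. It follows that
$d\geq0$ and that $P_X$ is a monic reciprocal polynomial of degree $d$ with
integer coefficients. Its value at $1$ is $g_k-g_{k-1}$ for large $k$, and so
\eqref{eq:wall} also gives
\begin{equation}\label{eq:value}
|P_X(1)|=q\,|\Tors H_1(X;\BZ)|.
\end{equation}
In particular, $1$ is not a root of $P_X$.

\section{Counting tori}\label{sec:tori}

Next we describe $G_X$ in terms of curves. Fix a generic $\omega$--compatible
almost complex structure $J$. We use the following properties of such a $J$
\cite{t1}. A simple $J$--holomorphic curve $C$ of genus $h$ satisfies
$K\cdot C\leq h-1$. Each class of square zero contains finitely many embedded
$J$--holomorphic tori. Finally, the normal Cauchy--Riemann operator of each
such torus is invertible on every finite unbranched cover of the torus.

The first property and the adjunction formula give $C^2\geq h-1$, with equality
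only if $C$ is embedded. So every irreducible curve in $X$ has nonnegative
square. Such a curve pairs nonnegatively with $v$, and the pairing is zero only
if its class is a multiple of $v$. Thus every component $C$ of a
$J$--holomorphic cycle in a class $e\equiv kv$ has $C^2=K\cdot C=0$, and is
therefore an embedded torus. Let $\mathcal{T}$ be the set of embedded
$J$--holomorphic tori $C$ with $[C]\equiv k_Cv$ for some $k_C>0$. They are
pairwise disjoint by positivity of intersections.

An invertible real Cauchy--Riemann operator has a sign, given by the mod 2
spectral flow to a complex linear one. For $C\in\mathcal{T}$, let $\delta$ be
the sign of the normal operator. Let $\delta_1,\delta_2,\delta_3$ be the signs
of its twists by the nontrivial characters
$\chi_1,\chi_2,\chi_3:\pi_1(C)\to\{\pm1\}$, and let $i$ be the number of
$\delta_j$ which equal $-1$. Taubes weights the multiples of $C$ by the
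coefficients of
$$f_C(t)=\left(\frac{(1-t^2)^i}{(1-t)(1-t^4)^{\lfloor i/2\rfloor}}\right)^{\delta}.$$
In our situation his definition of $\Gr$ reads
\begin{equation}\label{eq:product}
G_X(t)=\prod_{C\in\mathcal{T}}f_C(t^{k_C}).
\end{equation}

Ionel and Parker observed that these weights count unbranched covers \cite{ip}.
We need the exact form of their identity, so we check it here. For
$\Gamma\subset\pi=\pi_1(C)$ of finite index, let $C_\Gamma$ be the
corresponding cover and let $\sgn(C_\Gamma)$ be the sign of the normal operator
pulled back to it. Let $F(t)=\sum_{m\geq1}\mu(m)t^m$, where $\mu$ is the
M\"obius function. The identity is
\begin{equation}\label{eq:ip}
\log f_C(t)=\sum_{\Gamma\subset\pi}\frac{\sgn(C_\Gamma)}{[\pi:\Gamma]}\,
F\big(t^{[\pi:\Gamma]}\big).
\end{equation}

The pulled back operator splits according to the real irreducible
representations of the abelian group $\pi/\Gamma$. A two-dimensional
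representation gives an operator which commutes with a complex structure along
the whole pulled back path, so it does not affect the sign. Hence
$\sgn(C_\Gamma)$ is the product of $\delta$ and those $\delta_j$ for which
$\Gamma\subset\ker\chi_j$. In terms of indicator functions,
$$\sgn(C_\Gamma)=\delta\Big(1-2\sum_{\delta_j=-1}\mathbf{1}_{\Gamma\subset\ker\chi_j}
+4\lfloor i/2\rfloor\,\mathbf{1}_{\Gamma\subset2\pi}\Big).$$
The group $\BZ^2$ has $\sum_{a|n}a$ subgroups of index $n$. So for a subgroup
$\pi'\subset\pi$ of index $m$, M\"obius inversion gives
\begin{equation}\label{eq:mobius}
\sum_{\Gamma\subset\pi'}\frac{F(t^{[\pi:\Gamma]})}{[\pi:\Gamma]}=-\frac1m\log(1-t^m).
\end{equation}
Taking $\pi'=\pi$, $\ker\chi_j$ and $2\pi$ yields \eqref{eq:ip}.

\section{Gromov invariants of the covers}\label{sec:covers}

In this section and the next we assume that $b_1(X_\Lambda)=2$ for every
lattice $\Lambda$. Then $b_2(X_\Lambda)=2$, so pullback is an isomorphism on
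real cohomology in degrees one and two. Each $X_\Lambda$, with the pulled back
symplectic form, satisfies the hypotheses of Theorem \ref{thm:3}, and
$H_1(X_\Lambda;\BZ)/\Tors=\Lambda$.

Choose a map $X\to\BR^2/\BZ^2$ which induces the projection $\pi_1(X)\to\BZ^2$.
It pulls the orientation class back to $u$, so its degree on a torus
$C\in\mathcal{T}$ is $k_Cq>0$. Therefore $\pi_1(C)$ maps isomorphically onto a
lattice $\Lambda_C$ of index $k_Cq$. This is the step which uses the hypothesis
on $K$.

We may assume that $q=1$. Indeed, $G_X\neq1$ by \eqref{eq:value}, so
$\mathcal{T}$ contains a torus $C$. It lifts to a torus of square zero in
$X_{\Lambda_C}$ which has degree one over $\BR^2/\Lambda_C$, and so $q=1$ for
this cover. We replace $X$ by $X_{\Lambda_C}$. This is harmless, because we
will show that either (3) holds or $K\cdot[\omega]<0$, and both conclusions
descend to $X$.

With $q=1$, the pullback of $v$ to $X_\Lambda$ has degree one over
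$\BR^2/\Lambda$. So it is the primitive class $v$ of the cover, and $q=1$ there
as well. Consequently all of the polynomials $P_\Lambda=P_{X_\Lambda}$ have the
same degree $d$, and
\begin{equation}\label{eq:torsion}
|P_\Lambda(1)|=|\Tors H_1(X_\Lambda;\BZ)|.
\end{equation}

\bigskip

We claim that formula \eqref{eq:product} for $X_\Lambda$ can be evaluated with
the pullback $\tilde J$ of $J$, even though $\tilde J$ is not generic. A
$\tilde J$--holomorphic cycle in a class $e\equiv kv$ projects to a cycle of
the same kind in $X$. It is therefore supported on lifts of tori in
$\mathcal{T}$. These lifts are disjoint and embedded, and their normal
operators are invertible on all finite covers. Fix $k$ and let generic
structures $J'$ converge to $\tilde J$. Each lift in a class $e\equiv kv$
persists as a $J'$--holomorphic torus with the same four signs. Conversely, a
sequence of embedded $J'$--holomorphic tori in such a class has a subsequence
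converging to a stable map of genus one into the lifts. Since spheres in the
domain would be constant, stability makes this limit an unbranched cover of one
lift. The implicit function theorem gives a unique nearby $J'$--holomorphic
curve, which must be the corresponding cover of the persisting torus. It is
embedded only if the degree is one. This proves the claim.

A torus $C\in\mathcal{T}$ has $[\BZ^2:\Lambda+\Lambda_C]$ lifts to $X_\Lambda$.
Each is a copy of $C_{\Lambda\cap\Lambda_C}$ and represents
$[\Lambda:\Lambda\cap\Lambda_C]\,v$ modulo torsion. For
$\Gamma\subset\Lambda\cap\Lambda_C$ we have
$$\frac{[\BZ^2:\Lambda+\Lambda_C]}{[\Lambda\cap\Lambda_C:\Gamma]}
=\frac{[\BZ^2:\Lambda_C]}{[\Lambda:\Gamma]}.$$
So \eqref{eq:product} and \eqref{eq:ip} give
$$\log G_{X_\Lambda}(t)=\sum_{\Gamma\subset\Lambda}
\frac{\nu(\Gamma)}{[\Lambda:\Gamma]}\,F\big(t^{[\Lambda:\Gamma]}\big),
\qquad
\nu(\Gamma)=\sum_{C:\ \Lambda_C\supset\Gamma}[\BZ^2:\Lambda_C]\,\sgn(C_\Gamma).$$
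The sum defining $\nu(\Gamma)$ is finite. The important point is that it does
not depend on $\Lambda$. Setting $\phi=2-\nu$ and using \eqref{eq:mobius} with
$m=1$, we get
\begin{equation}\label{eq:logP}
-\log P_\Lambda(t)=\sum_{\Gamma\subset\Lambda}
\frac{\phi(\Gamma)}{[\Lambda:\Gamma]}\,F\big(t^{[\Lambda:\Gamma]}\big).
\end{equation}

\bigskip

Now we eliminate $\phi$. Write $P_\Lambda(t)=\prod_\alpha(1-\alpha t)$. Since
$P_\Lambda$ is monic and reciprocal, the $\alpha$'s are its roots, and they are
algebraic integers of degree at most $d$. Put
$$p_n(\Lambda)=\sum_\alpha\alpha^n\qquad\mbox{and}\qquad
P^{(n)}_\Lambda(t)=\prod_\alpha(1-\alpha^nt).$$
The Hecke operators act on functions of lattices by
$$(T_n\phi)(\Lambda)=\sum_{[\Lambda:\Gamma]=n}\phi(\Gamma),\qquad
(R_n\phi)(\Lambda)=\phi(n\Lambda).$$
They commute, they satisfy $T_{mn}=T_mT_n$ for coprime $m$ and $n$, and
$$T_{\ell^{j+1}}=T_\ell T_{\ell^j}-\ell R_\ell T_{\ell^{j-1}}$$
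for $\ell$ prime and $j\geq0$, where $T_{\ell^{-1}}=0$ \cite[VII.5]{serre}.
Comparing coefficients in \eqref{eq:logP} gives $p_n=S_n\phi$, where
$$S_n=\sum_{am=n}m\,\mu(m)\,T_a.$$
The $S_n$ are again multiplicative on coprime indices, and
$S_{\ell^j}=T_{\ell^j}-\ell T_{\ell^{j-1}}$. Thus $S_\ell=T_\ell-\ell$, while
$S_{\ell^{j+1}}=T_\ell S_{\ell^j}-\ell R_\ell S_{\ell^{j-1}}$ for $j\geq1$. It
follows that
\begin{equation}\label{eq:recursion}
\sum_{[\Lambda:\Gamma]=\ell}p_n(\Gamma)=p_{\ell n}(\Lambda)+
\left\{\begin{array}{ll}
\ell\,p_n(\Lambda)&\mbox{if }\ell\nmid n,\\[2pt]
\ell\,p_{n/\ell}(\ell\Lambda)&\mbox{if }\ell\mid n.
\end{array}\right.
\end{equation}
These relations are equivalent to the identity
\begin{equation}\label{eq:hecke}
P^{(\ell)}_\Lambda(t^\ell)\prod_{[\Lambda:\Gamma]=\ell}P_\Gamma(t)
\ =\ P_\Lambda(t)^\ell\;P^{(\ell)}_\Lambda(t)\;P_{\ell\Lambda}(t^\ell).
\end{equation}
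To see this, compare the coefficients of $t^n/n$ in minus the logarithm of each
side. The factors evaluated at $t^\ell$ contribute nothing if $\ell\nmid n$. If
$\ell\mid n$, they contribute $\ell\,p_n(\Lambda)$ on the left and
$\ell\,p_{n/\ell}(\ell\Lambda)$ on the right.

\section{Homology of the covers}\label{sec:homology}

We use \eqref{eq:hecke} twice. Large primes give a formula for the torsion, and
small primes show that the formula is not trivial.

Suppose that $\ell>d^2+1$. We claim that
\begin{equation}\label{eq:large}
P_{\ell\Lambda}=P^{(\ell)}_\Lambda.
\end{equation}
Both sides are monic reciprocal polynomials of degree $d$. If they differ, then
some $\beta$ is a root of $P_{\ell\Lambda}$ with greater multiplicity than it
is of $P^{(\ell)}_\Lambda$. By \eqref{eq:hecke}, every $\ell$--th root of
$\beta$ is then a root of one of the $P_\Gamma$, and so has degree at most $d$
over $\BQ$. The ratio of two of these roots is a primitive $\ell$--th root of
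unity. Its degree is $\ell-1$, so $\ell-1\leq d^2$, a contradiction.

Iterate \eqref{eq:large} and apply \eqref{eq:torsion}. If all prime factors of
$n$ exceed $d^2+1$, then
\begin{equation}\label{eq:fox}
|\Tors H_1(X_{n\Lambda};\BZ)|=\prod_\alpha|1-\alpha^n|
=\prod_{\zeta^n=1}|P_\Lambda(\zeta)|.
\end{equation}
This is Fox's formula, with the Alexander polynomial replaced by a polynomial
of Seiberg--Witten invariants.

\bigskip

Next we show that if $d>0$, then some $P_\Lambda$ has a root which is not a
root of unity. Suppose not. Only finitely many roots of unity have degree at
most $d$. So for each lattice $\Lambda_0$ we can define $N(\Lambda_0)$ to be
the least common multiple of the orders of the roots of all $P_\Lambda$ with
$\Lambda\subset\Lambda_0$. Choose $\Lambda_0$ to minimize $N=N(\Lambda_0)$.
Since $d>0$ and $1$ is never a root, $N>1$. Let $\ell$ be a prime dividing $N$.

For $\Lambda\subset\Lambda_0$, every zero of the left side of \eqref{eq:hecke}
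is an $N$--th root of unity. This is clear for the factors $P_\Gamma$. The
zeros of $P^{(\ell)}_\Lambda(t^\ell)$ are products of roots of $P_\Lambda$ with
$\ell$--th roots of unity, and $\ell$ divides $N$. Now let $\beta$ be a root of
$P_{\ell\Lambda}$. An $\ell$--th root of $\beta$ is a zero of the right side of
\eqref{eq:hecke}, so $\beta^{N/\ell}=1$. Every lattice contained in
$\ell\Lambda_0$ has the form $\ell\Lambda$ with $\Lambda\subset\Lambda_0$.
Hence $N(\ell\Lambda_0)$ divides $N/\ell$, contrary to the choice of
$\Lambda_0$.

\bigskip

We can now finish the proof of Theorem \ref{thm:3}. Assume that (2) fails, so
that \S\ref{sec:covers} applies. If $d=0$, then $K\equiv-2v$ and
$K\cdot[\omega]<0$. Since $X$ is minimal and $b_1>0$, it is ruled
\cite{liu,oo}.

If $d>0$, choose $\Lambda$ so that some root of $P_\Lambda$ is not a root of
unity. By Kronecker's theorem,
$$M=\prod_{|\alpha|>1}|\alpha|>1.$$
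We conclude as in the study of branched covers of knots \cite{gordon,riley}.
Let $L=(d^2+1)!$. By Dirichlet's approximation theorem there are infinitely
many $k$ such that $|\alpha^{Lk}-1|\leq|\alpha-1|/2$ for all roots $\alpha$ on
the unit circle. For $n=1+Lk$ these roots satisfy
$|1-\alpha^n|\geq|1-\alpha|/2>0$. All prime factors of $n$ exceed $d^2+1$, so
\eqref{eq:fox} bounds $|\Tors H_1(X_{n\Lambda};\BZ)|$ below by a positive
constant times $M^n$. Thus (3) holds for any $c$ with $1<c<M$.

\section{$X$ is ruled}\label{sec:ruled}

Let $X$ be as in Theorem \ref{thm:1}. Then $\chi=0$, $\pi_1(X)=\BZ^2$, and
$u=\pm S$. Each cover $X_\Lambda$ has $H_1(X_\Lambda;\BZ)=\Lambda$, so cases
(2) and (3) of Theorem \ref{thm:3} are impossible. Hence $X$ is ruled unless
$K$ is a nonzero multiple of $S$. If $K$ is a negative multiple of $S$, then
$K\cdot[\omega]<0$ and $X$ is ruled by \cite{liu,oo}. The two $S^2$--bundles
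over $T^2$ are distinguished by the parity of the intersection form, so a ruled
$X$ is diffeomorphic to the given one. This proves Theorem \ref{thm:1}.

The same argument works under a weaker assumption on the fundamental group. Let
$X$ be as in Theorem \ref{thm:3}, and let $\tilde X$ be its $\BZ^2$--cover.
There are exact sequences
$$H_1(\tilde X;\BZ)\to H_1(X_\Lambda;\BZ)\to\Lambda\to0,$$
so $X$ is ruled as soon as $H_1(\tilde X;\BZ)$ is finite.

\bigskip

To prove Theorem \ref{thm:2}, regard $T^2\times D^2$ as part of $T^2\times S^2$
with a product form, and replace it by $V$. The result is a closed symplectic
manifold $X$ homeomorphic to $T^2\times S^2$. The complement of $V$ is a
tubular neighborhood of a symplectic torus $T$ with $T^2=0$ and
$T\cdot S=\pm1$. Adjunction gives $K\cdot T=0$, so $K$ is not a positive
multiple of $S$. By Theorem \ref{thm:1}, $X$ is ruled.

Choose a compatible $J$ for which $T$ is holomorphic. Since $S$ generates
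$\pi_2(X)$, no bubbling occurs in this class, and the $J$--holomorphic spheres
in the class $S$ form a fibration of $X$ \cite{mcduff}. Each of them meets $T$
once and transversely. So $T$ is a section with trivial normal bundle, and the
complement $V$ of its tubular neighborhood is diffeomorphic to $T^2\times D^2$.

\bigskip

Finally, we indicate why the argument does not reach the case $K=mS$ with
$m>0$. There the tori counted by the Gromov invariant lie in multiples of $S$.
They have degree zero over $\BR^2/\BZ^2$, and the wall crossing term in
Theorem \ref{thm:wall} vanishes for their classes. So nothing takes the place
of \eqref{eq:value}. By Theorem \ref{thm:1}, an exotic symplectic
$S^2$--bundle over $T^2$, if there is one, must be of this kind.

\end{document}
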